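\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hol}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title{Resonances for almost every analytic Anosov map}
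\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The decay rate of resonances is determined for typical analytic Anosov diffeomorphisms on closed
manifolds of any dimension $d$. For almost every small analytic perturbation of any such map, the
$n$-th resonance has modulus between $\exp(-Cn^{1/d})$ and $\exp(-cn^{1/d})$ for all large $n$. In
particular, J\'ez\'equel's upper bound on the number of resonances is attained, up to a constant
factor and at all small scales, by a dense subset of every connected component of the space of
analytic Anosov diffeomorphisms. The proof expresses a derivative of the dynamical determinant as a sum
of squares of interpolation determinants over periodic orbits, and then finds orbits for which one of
these squares is large. No explicitly solvable example is needed.
\end{abstract}

\tableofcontents

\section{Introduction}

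Let $T$ be a (real-)analytic Anosov diffeomorphism of a closed connected analytic manifold $M$ of
dimension $d$, and let $w\colon M\to\R$ be analytic. On suitable anisotropic spaces the weighted
composition operator
\[ C_{T,w}\colon f\mapsto w\cdot f\circ T \]
has discrete non-zero spectrum. Its eigenvalues are the \emph{Pollicott--Ruelle resonances}, and for
$w=1$ they govern the asymptotics of correlation functions. Counted with multiplicity, they are the
reciprocals of the zeros of the entire function
\begin{equation}\label{eq:det}
d_{T,w}(z)=\exp\Big(-\sum_{m\geq1}\frac{z^m}{m}\sum_{T^mx=x}
\frac{w(x)w(Tx)\cdots w(T^{m-1}x)}{|\det(\operatorname{Id}-D_xT^m)|}\Big),
\end{equation}
see \cite{LT,BT}. We write $(\lambda_n)$ for the resonances ordered by decreasing modulus, and
$N_{T,w}(r)=\#\{n\colon|\lambda_n|\geq r\}$. Extending two-dimensional results from \cite{Ru,FR},
J\'ez\'equel \cite[Theorems 3 and 4]{J} proved that
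\begin{equation}\label{eq:upper}
N_{T,w}(r)=O(|\log r|^d)\quad(r\to0),\qquad
|d_{T,w}(z)|\leq C\exp\big(C\log^{d+1}(1+|z|)\big).
\end{equation}

Lower bounds are harder to come by, since for $w=1$ a hyperbolic toral automorphism has no resonance
other than $1$. Adam \cite{A} showed that generic perturbations of such an automorphism of $\T^2$ have at
least one more, and families with infinitely many explicit resonances were found in \cite{SBJ17,PS}.
Slipantschuk, Bandtlow and Just \cite[Theorem 1.3]{SBJ22} then constructed, in each homotopy class of
Anosov diffeomorphisms of $\T^2$, rational maps for which $-n^{-1/2}\log|\lambda_n|$ has a prescribed
positive limit. They suggested that decay of this type is generic, and raised the question of higher
dimensions.

The strongest general result we know of is also in \cite{J}, and adapts a potential-theoretic argument
of Bandtlow and Naud \cite{BN} for circle maps. It is a dichotomy: in each connected component of the
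space of analytic Anosov diffeomorphisms of $M$, the equality
\begin{equation}\label{eq:order}
\limsup_{r\to0}\frac{\log N_{T,1}(r)}{\log|\log r|}=d
\end{equation}
holds either for no map or for a dense set of maps. The examples of \cite{SBJ22} give the second
alternative on $\T^2$; see \cite{J26} for a recent account. This leaves two gaps. First, the method
needs a solvable example in the given component, and for $d\geq3$ we know of none apart from products.
Second, even on $\T^2$, the equality \eqref{eq:order} only identifies an exponent, and only along a
sequence of scales. The purpose of this article is to close both gaps.

\subsection{Statement of results}

We embed $M$ analytically in some $\R^{d'}$, and denote by $\pi$ the nearest-point projection of a
neighbourhood of $M$ onto $M$. For small $X\colon M\to\R^{d'}$ we put
\[ T_X=\pi\circ(T+X). \]
Every map close to $T$ has this form. Let $(\psi_i)_{i\in\N}$ be a real orthonormal basis of $L^2(M)$
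consisting of eigenfunctions of the Laplacian, with eigenvalues $\mu_i^2$, $\mu_i\geq0$. Given
$\beta,\eps>0$ we consider the analytic perturbations
\begin{equation}\label{eq:random}
X_\xi=\eps\sum_{i\in\N}e^{-\beta\mu_i}\psi_i\,\xi_i,\qquad
\xi=(\xi_i)_{i\in\N}\in\Xi:=\big([-1,1]^{d'}\big)^{\N},
\end{equation}
where $\Xi$ carries the product topology and the product of normalised Lebesgue measures.

\begin{theorem}\label{thm:main}
Let $T$ be an analytic Anosov diffeomorphism of a closed connected analytic manifold $M$ of dimension
$d$, let $w\colon M\to\R$ be analytic and not identically zero, and let $\beta>0$. There is $\eps_0>0$
such that, for every $\eps\in(0,\eps_0]$ and almost every $\xi\in\Xi$, the analytic Anosov
diffeomorphism $G=T_{X_\xi}$ satisfies
\begin{equation}\label{eq:main}
0<\liminf_{r\to0}\frac{N_{G,w}(r)}{|\log r|^d}\leq
\limsup_{r\to0}\frac{N_{G,w}(r)}{|\log r|^d}<\infty .
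\end{equation}
Equivalently, there are $c,C>0$, depending on $G$ and $w$, such that the resonances of $C_{G,w}$ satisfy
\[ \exp(-Cn^{1/d})\leq|\lambda_n|\leq\exp(-cn^{1/d})\qquad\text{for all large }n. \]
\end{theorem}

The upper bound in \eqref{eq:main} is \eqref{eq:upper}, and our contribution is the lower bound. No
assumption is made on cone fields, invariant volumes or transitivity. Letting $\eps\to0$ we obtain the
following.

\begin{cor}\label{cor:dense}
Every analytic Anosov diffeomorphism of $M$ is the limit, uniformly on a complex neighbourhood of $M$,
of analytic Anosov diffeomorphisms satisfying \eqref{eq:main} with $w=1$. In particular:
\begin{enumerate}[(i)]
\item the second alternative in the dichotomy of \cite{J} holds in every connected component, on every
manifold;
\item for every $d\geq2$, each homotopy class of Anosov diffeomorphisms of $\T^d$ contains analytic maps
for which $-\log|\lambda_n|$ is comparable to $n^{1/d}$.
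\end{enumerate}
\end{cor}

For (ii) we use that each such class contains a hyperbolic automorphism \cite{M}.

\begin{rem}
The words `almost every' cannot be dropped, as linear maps show. We do not prove that the two limits in
\eqref{eq:main} coincide, as they do for the examples of \cite{SBJ22}, and our perturbations are not
required to preserve a volume.
\end{rem}

\begin{rem}
Several tools are borrowed. Parametrising complex orbit segments by stable data at one end and unstable
data at the other goes back, in this context, to Rugh \cite{Ru}. Placing points of large Lelong number on
a hypersurface by $L^2$ methods is due to Bombieri \cite{Bo}, and we use it in the form of Demailly
\cite{D}. Random series of eigenfunctions were used by Sj\"ostrand \cite{Sj} to produce spectrum for
non-selfadjoint differential operators.
\end{rem}

The article proceeds as follows. Section~\ref{sec:pert} shows that the Taylor coefficients $a_n$ of
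\eqref{eq:det} depend holomorphically on the map, and introduces a non-degeneracy condition which holds
almost surely. In Section~\ref{sec:formula} we test the $n$-th derivative of $a_n$ against a function
chosen to remove all cancellation between periodic orbits. In Section~\ref{sec:orbits} we prove that a
non-degenerate map has short periodic orbits on which a given holomorphic function is not too small.
Section~\ref{sec:proof} combines the two results to bound the derivative from below, and deduces
Theorem~\ref{thm:main}. Two routine proofs are deferred to the appendix.

\section{Perturbations of analytic Anosov diffeomorphisms}\label{sec:pert}

\subsection{Complex neighbourhoods}

\begin{notation}
Let $M_\C\subset\C^{d'}$ be a complexification of $M$. The map $\pi$ extends to a holomorphic retraction of
a neighbourhood of $M$ in $\C^{d'}$ into $M_\C$. A \emph{complex neighbourhood} is a connected, relatively
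compact open neighbourhood $U$ of $M$ in $M_\C$, and $\Hol(U)$ is the space of bounded holomorphic
functions on $U$ with the supremum norm $\|\cdot\|_U$. A function or map is \emph{real} if it takes real
values on $M$. We write $e$ for the first basis vector of $\R^{d'}$, and assume that the first coordinate
$z_1$ is not constant on $M$. Constants $c,C>0$ may change from line to line.
\end{notation}

We use three classical facts on eigenfunctions (see \cite{BdM,Le} for the last two). The number of
$\mu_i\leq\mu$ is $O(\mu^d)$. For each $c>0$ there is a complex neighbourhood $U$ with
$\|\psi_i\|_U\leq Ce^{c\mu_i}$ for all $i$. For each $U$ there is $c>0$ with
$|\langle h,\psi_i\rangle|\leq Ce^{-c\mu_i}\|h\|_U$ for all $h\in\Hol(U)$.

We fix $U$ so small that $T$ and $w$ are holomorphic and bounded on $U$, the set $T(U)$ is relatively
compact in the domain of $\pi$, and $\sum_ie^{-\beta\mu_i}\|\psi_i\|_U<\infty$. Then $\xi\mapsto X_\xi$ is
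continuous from $\Xi$ to $\Hol(U)^{d'}$. We next fix $c_0>0$ and $U_0\subset U$ with
\begin{equation}\label{eq:eigen}
|\langle h,\psi_i\rangle|\leq Ce^{-3c_0\mu_i}\|h\|_U,\qquad\|\psi_i\|_{U_0}\leq Ce^{c_0\mu_i}.
\end{equation}
In particular, the eigenfunction expansion of any $h\in\Hol(U)$ converges in $\Hol(U_0)$.

\subsection{Complex orbits}

Let $F$ be an analytic Anosov diffeomorphism of $M$, holomorphic and bounded on a complex neighbourhood
$V$. On the complexified tangent spaces we use an adapted norm $|v|=\max(|v^u|,|v^s|)$, for which $DF$
contracts $E^s$ and $DF^{-1}$ contracts $E^u$ uniformly, and the charts $\phi_x(v)=\pi(x+v)$, $x\in M$. Let
$(x_j)_{j\in J}$ be a sequence in $M$ indexed by an interval $J\subset\Z$, and let $\rho>0$. We say that an
orbit $(z_j)_{j\in J}$ of a holomorphic map $G\colon V\to M_\C$ \emph{shadows} $(x_j)$ if
$z_j=\phi_{x_j}(v_j)$ with $|v_j|\leq\rho$ for all $j$. If $J=[j_-,j_+]$ is finite, we call
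$\zeta=(v^u_{j_+},v^s_{j_-})$ the \emph{data} of the orbit.

\begin{lem}\label{lem:shadow}
There is $\theta\in(0,1)$ such that, for every small $\rho>0$, there is $\eps_1>0$ with the following
properties. Suppose $\|G-F\|_V\leq\eps_1$ and $\dist(Fx_j,x_{j+1})\leq\eps_1$ for all $j$.
\begin{enumerate}[(i)]
\item If $J=\Z$, there is a unique shadowing orbit, and $|v_j|\leq\rho/4$. If $J$ is finite, there is a
unique shadowing orbit with any given data $|\zeta|\leq\rho$, and $|v_j|\leq\max(|\zeta|,\rho/4)$. These
orbits depend continuously on $G$, and holomorphically on $\zeta$ and on holomorphic parameters of $G$.
They lie in $M$ if $G$ and $\zeta$ are real.
\item If $J$ is finite, the orbits with data $\zeta,\tilde\zeta$ satisfy
$|v_j-\tilde v_j|\leq\theta^{\min(j-j_-,\,j_+-j)}|\zeta-\tilde\zeta|$.
\item If $J=\Z$ and $(x_j)$ is $m$-periodic, then so is $(z_j)$, and
$|\det(\operatorname{Id}-D_{z_0}G^m)|\geq(1-\theta)^d$.
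\end{enumerate}
\end{lem}

The proof is the usual contraction argument and is given in the appendix. For small real $X$ we write
\[ d_{T_X,w}(z)=\sum_{n\geq0}a_n(X)(-z)^n. \]

\begin{lem}\label{lem:holo}
There are $\eps_2,C>0$ such that each $a_n$ extends holomorphically to the ball $\|X\|_{U_0}<\eps_2$ in
$\Hol(U_0)^{d'}$, where it satisfies $|a_n|\leq C^n$.
\end{lem}

\begin{proof}
Let $t_m(X)$ be the inner sum in \eqref{eq:det} for $T_X$. By structural stability, for small real $X$ the
map $T_X$ is Anosov and its periodic orbits are those shadowing the periodic orbits of $T$. By
Lemma~\ref{lem:shadow}, these orbits continue holomorphically to a ball independent of $m$, on which the
determinants are bounded away from zero. For real $X$ each determinant thus has constant sign. Since $T^m$
has at most $C^m$ fixed points, $t_m$ extends holomorphically with $|t_m|\leq C^m$. Hence \eqref{eq:det} is
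majorised coefficientwise by $(1-Cz)^{-1}$.
\end{proof}

For small real $X$ we put
\begin{equation}\label{eq:Gamma}
\Gamma(x,t)=\pi(T(x)+X(x)+te),\qquad v_X(x)=\partial_t\,z_1(\Gamma(x,t))\big|_{t=0}.
\end{equation}
Then $v_0(x)$ is the squared length of the projection of $e$ to the tangent space at $Tx$, so
$v_0\not\equiv0$. We can therefore fix an open set $M_0\subset M$ on which $|wv_0|$ is bounded below and on
which some $d$ of the ambient coordinates form a chart.

We now choose $\eps_0$ so small that the following hold for $\eps\leq\eps_0$. First,
$\|X_\xi\|_U\leq\eps_2/4$ for all complex $\xi$ with coordinates of modulus at most $1$. Second, for
$X=X_\xi$, $\xi\in\Xi$, the map $\Gamma$ is holomorphic and bounded for $x\in U$ and small $t$, and $|wv_X|$
is bounded below on $M_0$, all uniformly in $\xi$. From now on $\eps$ is fixed.

\subsection{Non-degenerate maps}

Let $p$ be a point of period $q$ of an analytic Anosov diffeomorphism $G$. Suppose that the eigenvalues
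$\omega_1,\dots,\omega_d$ of $D_pG^q$ are \emph{multiplicatively independent}, that is, $\omega^\alpha\neq1$
for all $\alpha\in\Z^d\setminus\{0\}$. Denote by $A_u$ the restriction of $D_pG^{-q}$ to $E^u$, and by $A_s$
the restriction of $D_pG^q$ to $E^s$. These are non-resonant contractions with simple spectrum. By
Poincar\'e's linearisation theorem, the complexified local unstable and stable manifolds of $p$ have
holomorphic parametrisations $\Psi_u,\Psi_s$, tangent to the inclusions of $E^u,E^s$, with
\[ G^{-q}\circ\Psi_u=\Psi_u\circ A_u,\qquad G^q\circ\Psi_s=\Psi_s\circ A_s. \]
They persist under small perturbations, and depend holomorphically on the restriction of the map to an
arbitrarily small complex neighbourhood of the orbit of $p$, see for example \cite{CFL}. If
$(\gamma_j)_{j\in\Z}$ is an orbit of $G^q$ homoclinic to $p$, there are vectors $y^u,y^s$ with
\begin{equation}\label{eq:y}
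\gamma_{-j}=\Psi_u(A_u^jy^u),\qquad\gamma_j=\Psi_s(A_s^jy^s)\qquad\text{for large }j.
\end{equation}

\begin{defn}
The map $G$ is \emph{non-degenerate} if it has a periodic point with multiplicatively independent
eigenvalues, and a homoclinic orbit to this point for which no coordinate of $y^u$ or $y^s$ in a basis of
eigenvectors vanishes.
\end{defn}

\begin{prop}\label{prop:generic}
The map $T_{X_\xi}$ is non-degenerate for almost every $\xi\in\Xi$.
\end{prop}

\begin{proof}
An Anosov diffeomorphism has an infinite basic set, since $M$ is not a finite union of stable manifolds of
periodic points. So $T$ has a point $p$, of minimal period $q$, with a homoclinic orbit (see \cite{KH}), and
by structural stability the same holds for the continuation $p_X$.

For $\alpha\in\Z^d\setminus\{0\}$, the product of $\omega^\alpha-1$ over all orderings of the eigenvalues is
a non-zero rational function of the matrix. Evaluating it at $D_{p_X}T_X^q$ gives a holomorphic function of
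$X$. The span of the $\psi_i$ is dense in $C^1(M)$, so it realises all $1$-jets on the orbit of $p$. If $X$
vanishes on this orbit and $D_pX$ varies, then $D_pT^q_X$ covers an open set of matrices. Our function
therefore does not vanish identically on $\Xi$. By Lemma~\ref{lem:null}, the eigenvalues are multiplicatively
independent for almost every $\xi$.

Fix such a $\xi^0$, and put $X^0=X_{\xi^0}$, $G=T_{X^0}$. Let $(x_j)_{j\in\Z}$ be the $G$-orbit of a
homoclinic point. By Lemma~\ref{lem:shadow} it continues holomorphically, and so the coordinates of $y^u$ and
$y^s$ are holomorphic functions of $X$ near $X^0$ in $\Hol(U_0)^{d'}$. We claim that each has non-zero
derivative at $X^0$ in some polynomial direction.

Take $R>\operatorname{diam}M$, and set $\chi_n(z)=(1-R^{-2}\sum_l(z_l-x_{0,l})^2)^n$. As $n\to\infty$, these
polynomials tend to $0$ boundedly on $M\setminus\{x_0\}$, and uniformly on a small complex neighbourhood of
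the periodic orbit. So the derivative of $\Psi_u$ in the direction $\chi_ne'$, where $e'\in\R^{d'}$, tends to
$0$. The derivative of $x_j$ in this direction is the bounded solution of the variational equation,
\[
\sum_{i<j}DG^{\,j-i-1}\chi_n(x_i)g_i^s-\sum_{i\geq j}DG^{\,j-i-1}\chi_n(x_i)g_i^u,\qquad
g_i=D\pi\big(T(x_i)+X^0(x_i)\big)e'.
\]
For $j<0$ it tends to $-DG^{\,j-1}g_0^u$, which is an arbitrary vector of $E^u(x_j)$ as $e'$ varies. Choosing
$j<0$ with $x_j$ in the range of $\Psi_u$ proves the claim for $y^u$. For $y^s$ we take $j>0$ and use the
limit $DG^{\,j-1}g_0^s$.

Polynomials lie in the closed span of the $\psi_i$ in $\Hol(U_0)$. Hence each coordinate has a non-zero
partial derivative with respect to $\xi$ at $\xi^0$. By Lemma~\ref{lem:null}, almost every $\xi$ in a
neighbourhood of $\xi^0$ gives a non-degenerate map. Countably many such neighbourhoods cover all the
$\xi^0$ considered.
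\end{proof}

\section{A formula without cancellation}\label{sec:formula}

In this section $X=X_\xi$ and $G=T_X$ are fixed. With $\Gamma$ as in \eqref{eq:Gamma}, we have
$T_{X+he}(x)=\Gamma(x,h(x))$ for small scalar functions $h$. For a permutation $\sigma\in S_n$ let
\[ \mathcal P_\sigma=\{x\in M^n\colon Gx_j=x_{\sigma(j)}\text{ for all }j\}. \]
For $x\in\mathcal P_\sigma$, let $\mathcal J_\sigma(x)$ be the product over the cycles of $\sigma$ of
$|\det(\operatorname{Id}-D_{x_j}G^m)|$, where $m$ is the length of the cycle and $j$ is any of its elements.
Expanding the exponential in \eqref{eq:det} gives
\begin{equation}\label{eq:an}
a_n(X)=\frac1{n!}\sum_{\sigma\in S_n}\sgn(\sigma)\sum_{x\in\mathcal P_\sigma}
\frac{w(x_1)\cdots w(x_n)}{\mathcal J_\sigma(x)}.
\end{equation}
The terms of this sum cancel almost completely. We avoid the cancellation by passing to a derivative.

\begin{notation}
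Let $f=(f_1,\dots,f_{2n})$ be a column of real polynomials on $\R^{d'}$, and put
$\dot f(x)=\partial_tf(\Gamma(x,t))|_{t=0}$. For $x,y\in M^n$ define
\begin{align*}
\Delta(x,y)&=\det\big[f(x_1),\dots,f(x_n),f(y_1),\dots,f(y_n)\big],\\
E(x)&=\det\big[f(Gx_1),\dots,f(Gx_n),\dot f(x_1),\dots,\dot f(x_n)\big],\\
W(x)&=\Delta(x,Gx)\,E(x)\,w(x_1)\cdots w(x_n),
\end{align*}
where $G$ acts coordinatewise. Expanding both determinants writes $W$ as a sum of $(2n)!^2$ products
$\pm h_1(x_1)\cdots h_n(x_n)$. We denote by $D^na_n(X)[W]$ the corresponding sum of the derivatives
$\pm D^na_n(X)[h_1e,\dots,h_ne]$.
\end{notation}

\begin{prop}\label{prop:formula}
We have
\[
D^na_n(X)[W]=(-1)^n\sum_{\sigma\in S_n}\sum_{x\in\mathcal P_\sigma}
\frac{E(x)^2\,w(x_1)^2\cdots w(x_n)^2}{\mathcal J_\sigma(x)}.
\]
\end{prop}

\begin{proof}
Fix $\sigma$ and $x^0\in\mathcal P_\sigma$, and choose a chart around each point of $x^0$. For $x$ near $x^0$
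and small $t\in\R^n$ put
\[ \Theta(x,t)=\big(x_{\sigma(j)}-\Gamma(x_j,t_j)\big)_{j=1}^n\in\R^{nd}. \]
Then $|\det D_x\Theta(x^0,0)|=\mathcal J_\sigma(x^0)\neq0$, so $\Theta(\cdot,t)$ has a unique zero $x(t)$ near
$x^0$. Let $\chi$ be the product of $\prod_jw(x_j)$ with a smooth cutoff which equals $1$ near $x^0$ and has
small support. For small real $h$, the term of the inner sum in \eqref{eq:an} for $X+he$ which continues
$x^0$ is
\[ I(h)=\int\chi(x)\,\delta\big(\Theta(x,h(x_1),\dots,h(x_n))\big)\,dx. \]
We may differentiate under the integral. Indeed, if $\delta$ is replaced by a mollifier, a change of variables
shows that the integrals converge together with all derivatives in the parameters. A derivative in the
direction $h_i$ acts on $\delta(\Theta(x,t))$ as $\sum_jh_i(x_j)\partial_{t_j}$. By linearity,
\[
D^nI(0)[W]=\sum_{j_1,\dots,j_n=1}^n\partial_{t_{j_1}}\cdots\partial_{t_{j_n}}\Big|_{t=0}
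\int\chi(x)\,W(x_{j_1},\dots,x_{j_n})\,\delta(\Theta(x,t))\,dx.
\]
The function $W$ is symmetric, and it vanishes whenever two of its arguments agree. Only the terms with
distinct $j_1,\dots,j_n$ remain, and so
\[ D^nI(0)[W]=n!\,\partial_{t_1}\cdots\partial_{t_n}Q(t,0)\big|_{t=0}, \]
where, for small $t,t'\in\R^n$,
\[
Q(t,t')=\frac{\Delta\big(x,(\Gamma(x_j,t'_j))_j\big)\,E(x)\prod_jw(x_j)^2}{|\det D_x\Theta(x,t)|}
\bigg|_{x=x(t)}.
\]

If $t'_j=t_j$ for some $j$, then $\Gamma(x_j,t_j')=x_{\sigma(j)}$ at $x=x(t)$, and $\Delta$ has two equal
columns. Hence $Q(t,t')=R(t,t')\prod_j(t'_j-t_j)$ with $R$ smooth, and
\[
\partial_{t_1}\cdots\partial_{t_n}Q(0,0)=(-1)^nR(0,0)=(-1)^n\partial_{t'_1}\cdots\partial_{t'_n}Q(0,0).
\]
In the last expression only $\Delta$ is differentiated. This produces
\[ \det\big[f(x^0_1),\dots,f(x^0_n),\dot f(x^0_1),\dots,\dot f(x^0_n)\big]=\sgn(\sigma)E(x^0), \]
because $Gx_j^0=x^0_{\sigma(j)}$. Thus
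$D^nI(0)[W]=(-1)^nn!\sgn(\sigma)E(x^0)^2\prod_jw(x^0_j)^2/\mathcal J_\sigma(x^0)$. Inserting this into
\eqref{eq:an} finishes the proof.
\end{proof}

To bound the derivative from below it now suffices to find one invariant set of $n$ points on which $E$ is
not too small. The next section provides the orbits from which this set will be built.

\section{Periodic orbits and holomorphic functions}\label{sec:orbits}

The main result of this section is the following.

\begin{prop}\label{prop:orbits}
Let $G_0$ be a non-degenerate analytic Anosov diffeomorphism, holomorphic and bounded on $U$. There are
$C,\Lambda_0,\eps_3>0$ with the following property. Let $G\colon U\to M_\C$ be real and holomorphic with
$\|G-G_0\|_U<\eps_3$, let $\Lambda\geq\Lambda_0$, and let $H\in\Hol(U)$ satisfy
\[ \|H\|_U\leq1,\qquad\sup_M|H|\geq e^{-\Lambda}. \]
Then $G$ has a periodic orbit $O\subset M$ with
\[ \#O\leq C\log\Lambda,\qquad\prod_{x\in O}|H(x)|\geq e^{-C\Lambda\#O}. \]
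\end{prop}

We rely on standard properties of plurisubharmonic (psh) functions, see \cite{Ho}. On a connected complex
manifold, the psh functions $u\leq0$ whose supremum on a given compact set is at least $-1$ form a compact
subset of $L^1_{\rm loc}$. The supremum of a psh function $u$ over the ball $B(y,t)$ of any norm is a convex
increasing function of $\log t$. Its quotient by $\log t$ tends to the Lelong number $\nu(u,y)$ as $t\to0$.

We first reduce to the case where the periodic point $p$ in the definition of non-degeneracy is fixed. Replace
$G_0,G,H$ by $G_0^q$, $G^q$ and $\prod_{j<q}H\circ G^j$, and shrink $U$. By the compactness property, the mean
of each $\log|H\circ G^j|$ over a ball of fixed radius centred on $M$ is at least $-C\Lambda$. So the new
function $H$ satisfies $|H|\leq1$ and
\begin{equation}\label{eq:balls}
\sup_{\mathcal B}\log|H|\geq-C_t\Lambda\quad\text{for every complex ball $\mathcal B$ of small radius $t$
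centred on $M$.}
\end{equation}
This is all we shall use, and the conclusion for the new data implies the original one.

We apply Lemma~\ref{lem:shadow} to $F=G_0$ with a small $\rho\leq1/4$. In the complexified tangent space at $p$
we put $B=B(0,\rho)$ and $B'=B(0,\rho/2)$, and for $u$ psh on $B$ we define
\[ \ind(u)=\sup_Bu-\sup_{B'}u\geq0. \]
Index the homoclinic orbit so that $\gamma_j$ is very close to $p$ for $j\leq0$ and for $j\geq\ell$. Then
Lemma~\ref{lem:shadow} applies to every sequence obtained by inserting copies of the \emph{excursion}
$\gamma_0\cdots\gamma_\ell$ into the constant sequence $p$, and $(\gamma_j)$ shadows the sequence with a single
excursion. For $b=(b^u,b^s)\in\N^2$ let
\[ Y_b=\big((\phi_p^{-1}\gamma_{-b^u})^u,\ (\phi_p^{-1}\gamma_{\ell+b^s})^s\big)\in B(0,\rho/8). \]

\subsection{Lelong numbers along a homoclinic orbit}

Non-degeneracy enters only through the next lemma.

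\begin{lem}\label{lem:spread}
For every $\eta>0$ there is a finite set $I=I^u\times I^s\subset\N^2$ such that, for all small $\delta>0$ and
all psh functions $u$ on $B$ with $\sup_Bu=0$,
\[ \frac1{\#I}\sum_{b\in I}\Big|\sup_{B(Y_b,\delta)}u\Big|\leq\eta\,\ind(u)\log\frac1\delta. \]
\end{lem}

\begin{proof}
By homogeneity it suffices to prove the bound $\eta\log(1/\delta)$ on the compact set $\mathcal K$ of psh
functions $u\leq0$ on $B$ whose supremum on $\overline{B'}$ is at least $-1$. By convexity, their Lelong numbers
on $B(0,\rho/8)$ are bounded by a constant $C_0$. Fix $\eta'>0$ with $(1+C_0)\eta'<\eta$.

\emph{Step 1: from Lelong numbers to zeros.} Let $u\in\mathcal K$, and take $z_0\in\overline{B'}$ with
$u(z_0)\geq-1$. Fix $m\geq d/\eta'$. The Ohsawa--Takegoshi theorem \cite{OT}, applied to the point $z_0$, gives
a holomorphic function $g$ on $B$ with
\[ g(z_0)=1,\qquad\int_B|g|^2e^{-2mu}\leq Ce^{-2mu(z_0)}\leq Ce^{2m}, \]
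where $C$ depends only on $B$. If $\nu(u,y)\geq\eta'$, then $e^{-2mu}$ is not integrable near $y$, so $g(y)=0$.
As $u\leq0$, all these functions $g$ lie in a family $\mathcal G$ which is compact for locally uniform
convergence and does not contain $0$.

\emph{Step 2: from $\mathcal G$ to polynomials.} By \eqref{eq:y} there is a local biholomorphism $\Phi$ fixing
$0$ such that, after replacing $y^s$ by $A_s^\ell y^s$,
\[ Y_b=\Phi\big(A_u^{b^u}y^u,\,A_s^{b^s}y^s\big)\qquad\text{for large }b^u,b^s. \]
We use coordinates in which $A=A_u\oplus A_s$ is diagonal. The moduli of its entries lie in an interval
$[\alpha_-,\alpha_+]\subset(0,1)$. By compactness there is $D_0$ such that every $g\circ\Phi$, $g\in\mathcal G$,
has a Taylor coefficient of degree at most $D_0$ and modulus at least $c$, while its coefficients of degree $k$
are bounded by $C^{k+1}$. Choose $D_1\geq D_0+1$ with $\alpha_+^{D_1}<\alpha_-^{D_0}$.

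Let $g_j\in\mathcal G$, and divide $g_j\circ\Phi\circ A^j$ by its largest coefficient of degree at most $D_1$.
That coefficient has modulus at least $c\alpha_-^{jD_0}$, so the terms of degree above $D_1$ tend to zero
locally uniformly on $\C^d$ as $j\to\infty$. Hence every subsequence of the normalised functions has a further
subsequence converging to a non-zero polynomial of degree at most $D_1$.

\emph{Step 3: the choice of $I$.} No non-zero polynomial on $E^u$ vanishes on the whole sequence
$(A_u^jy^u)_{j\geq1}$. This follows from the Vandermonde determinant, because the coordinates of $y^u$ are
non-zero and distinct monomials in the eigenvalues have distinct values. So the sequence is not contained in a
finite union of algebraic hypersurfaces.

Associate to each point of $E^u$ the vector of its monomials of degree at most $D_1$. We can select terms of the
sequence one at a time, so that each new vector lies outside all proper subspaces spanned by previous ones. Let
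$D_2$ be the number of monomials of degree at most $D_1$ in $d$ variables. We obtain sets $I_0^u\subset\N$ of any
size $n_0$ such that a non-zero polynomial of degree at most $D_1$ vanishes at fewer than $D_2$ of the points
$A_u^jy^u$, $j\in I_0^u$. Choose $I_0^s$ likewise. A non-zero polynomial of degree at most $D_1$ on $\C^d$ then
vanishes at no more than $2D_2n_0$ of the $n_0^2$ points of the product. We take $n_0\geq2D_2/\eta'$.

Put $I=(j+I_0^u)\times(j+I_0^s)$. If $j$ is large, each $g\in\mathcal G$ vanishes at no more than $\eta'\#I$ of
the points $Y_b$, $b\in I$. Otherwise Step 2 would give a polynomial with too many zeros on the product. With
Step 1 we conclude that
\begin{equation}\label{eq:lelong}
\frac1{\#I}\sum_{b\in I}\nu(u,Y_b)\leq\eta'+C_0\eta'<\eta\qquad(u\in\mathcal K).
\end{equation}

\emph{Step 4: uniformity.} For $\delta<\rho/2$, let $L_\delta(u)$ be the average over $b\in I$ of
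$|\sup_{B(Y_b,\delta)}u|/\log(\rho/2\delta)$. As $\delta$ decreases to $0$, convexity and $u\leq0$ imply that
$L_\delta(u)$ decreases to the left-hand side of \eqref{eq:lelong}. The supremum of a psh function over an open
ball is its essential supremum, so $L_\delta$ is upper semicontinuous on $\mathcal K$. The compact sets
$\{L_\delta\geq\eta\}$ are therefore nested and have empty intersection. Hence they are empty for small $\delta$.
\end{proof}

\subsection{Random periodic orbits}

The orbit in Proposition~\ref{prop:orbits} will follow the excursion repeatedly, with random waiting times near
$p$. Revealing the waiting times one at a time confines each point of the orbit to a nested sequence of complex
cells. We show that the index of $\log|H|$ on these cells decays geometrically in expectation.

\begin{proof}[Proof of Proposition~\ref{prop:orbits}]
\emph{Step 1: constants.} As $\rho$ is small, $G$ and $G^{-1}$ are defined along all shadowing orbits, and have
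Lipschitz constant at most some $C_*$ in the charts $\phi_x$, uniformly for $G$ near $G_0$. Fix $t_0\in\N$ and
$K\geq2$ with $\theta^{t_0}<1/4$ and $C_*^3\theta^K<1$. Let $I$ be given by Lemma~\ref{lem:spread} for
\[ \eta=\big(16Kt_0\log(1/\theta)\big)^{-1}. \]
Next take an integer $L$, large in terms of all previous choices, and put $\delta=4\rho\theta^L$. Finally take
$\eps_3$ so small that the $G$-orbit $\gamma^G$ which shadows the single excursion is within $\rho\theta^L$ of
$(\gamma_j)$ in the charts.

\emph{Step 2: words and cells.} Let $k_*=\lceil2\log_2\Lambda\rceil$ and $m=2k_*+2$. For $i\in\Z/m\Z$, choose
$b_i\in I$ and $\tau_i\in[L,2L)\cap\Z$ independently and uniformly, and form the words
\[
\Omega_i=\underbrace{p\cdots p}_{b_i^u}\ \gamma_0\cdots\gamma_\ell\
\underbrace{p\cdots p}_{b_i^s}\ \underbrace{p\cdots p}_{\tau_i}.
\]
They have length at most $3L$, even if $\tau_i$ is increased by $t_0$. Call the first letter of $\Omega_i$ its
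\emph{entry}, and the last letter of the group of length $b_i^s$ its \emph{exit}. The concatenation of the words
is a periodic sequence. It is shadowed by a periodic orbit $(z_j)$ of $G$ in $M$.

For $1\leq k\leq k_*$, let $J_k$ be the time interval from the exit of $\Omega_{-k}$ to the entry of $\Omega_k$.
The sequence on $J_k$ is determined by $\tau_{-k}$ and the pairs $(b_i,\tau_i)$ with $|i|<k$. Let $\mathcal F_k$
be the $\sigma$-algebra generated by these variables. For $\zeta\in B$, let $Z_k(\zeta)$ be the shadowing orbit
on $J_k$ with data $\zeta$. By uniqueness, the restriction of $Z_{k+1}(\zeta)$ to $J_k$ is $Z_k(\kappa(\zeta))$
for a holomorphic map $\kappa$. With $Y=Y_{(b_k^u,b_{-k}^s)}$, we claim that
\begin{equation}\label{eq:kappa}
B(\kappa(0),\delta^K)\subset\kappa(B')\subset\kappa(B)\subset B(Y,\delta).
\end{equation}

For the last inclusion, note that in $J_{k+1}$ the entry of $\Omega_k$ is preceded, and its exit is followed, by
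at least $L$ letters $p$. By Lemma~\ref{lem:shadow}(ii), at this entry $Z_{k+1}(\zeta)$ is within $2\rho\theta^L$
of $\gamma^G_{-b_k^u}$, and hence within $3\rho\theta^L$ of $\gamma_{-b_k^u}$. The same argument applies at the
exit of $\Omega_{-k}$.

For the first inclusion, let $|\zeta'-\kappa(0)|<\delta^K$. Then $Z_k(\zeta')$ is within $\delta^K$ of
$Z_{k+1}(0)$ on $J_k$. Extend it to $J_{k+1}$ by iterating $G$ and $G^{-1}$ at most $3L$ times. The distance
remains below $C_*^{3L}\delta^K<\rho/4$. By Lemma~\ref{lem:shadow}(i), the extension is $Z_{k+1}(\zeta)$ for some
$\zeta\in B'$, and $\kappa(\zeta)=\zeta'$. This proves \eqref{eq:kappa}.

\emph{Step 3: decay of the index.} Fix a position $j$ in $\Omega_0$, and set
\[ u_k(\zeta)=\log|H(Z_k(\zeta)_j)|,\qquad s_k=\sup_Bu_k\leq0. \]
Then $u_k$ is $\mathcal F_k$-measurable and $u_{k+1}=u_k\circ\kappa$. The extension argument of Step 2 shows that
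the points $Z_1(\zeta)_j$, $\zeta\in B'$, cover a ball centred at $Z_1(0)_j\in M$, with radius independent of $G$,
$\Lambda$ and the words. By \eqref{eq:balls}, both $|s_1|$ and $\ind(u_1)$ are at most $C\Lambda$. We claim that
\begin{equation}\label{eq:decay}
\E[\ind(u_{k+1})\mid\mathcal F_k]\leq\tfrac12\ind(u_k),\qquad
\E[s_k-s_{k+1}\mid\mathcal F_k]\leq C\ind(u_k).
\end{equation}

Put $u=u_k-s_k$ and $o(Y)=|\sup_{B(Y,\delta)}u|$. Fix $b_k$ and $b_{-k}$. Write $\kappa_{\tau,\tau'}$ for the map
$\kappa$ obtained when $\tau_k=\tau$ and $\tau_{-k-1}=\tau'$. We allow $L\leq\tau,\tau'<2L+t_0$, for which
\eqref{eq:kappa} still holds, and put $s(\tau,\tau')=\sup_Bu\circ\kappa_{\tau,\tau'}$.

The supremum $\mathfrak m(t)$ of $u$ over $B(\kappa(0),t)$ is convex in $\log t$, and $\mathfrak m(\rho/2)\leq0$.
For large $L$ this gives $\mathfrak m(\delta^K)\geq2K\mathfrak m(2\delta)$. Since
$B(Y,\delta)\subset B(\kappa(0),2\delta)$, it follows from \eqref{eq:kappa} that
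\begin{equation}\label{eq:range}
-2K\,o(Y)\leq s(\tau,\tau')\leq0.
\end{equation}

Now increase both waiting times by $t_0$. By Lemma~\ref{lem:shadow}, the restriction to the shorter interval of
any orbit on the longer one has data of norm at most $\rho/4+\rho\theta^{t_0}<\rho/2$. Therefore
\[ \ind(u\circ\kappa_{\tau,\tau'})\leq s(\tau,\tau')-s(\tau+t_0,\tau'+t_0). \]
Summing over the $L^2$ pairs in $[L,2L)^2$, the right-hand side telescopes. At most $2t_0L$ terms with a minus
sign survive. By \eqref{eq:range}, the average of $\ind(u\circ\kappa_{\tau,\tau'})$ is thus at most
$4Kt_0\,o(Y)/L$.

Finally, $(b_k^u,b_{-k}^s)$ is uniform on $I$ and independent of $\mathcal F_k$. By Lemma~\ref{lem:spread},
\[ \E[o(Y)\mid\mathcal F_k]\leq\eta\ind(u)\log(1/\delta)\leq2\eta L\log(1/\theta)\ind(u). \]
The first inequality in \eqref{eq:decay} follows from the choice of $\eta$, and the second from
\eqref{eq:range}.

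\emph{Step 4: conclusion.} Iterating \eqref{eq:decay} gives
\[ \E[\ind(u_{k_*})\mid\mathcal F_1]\leq C/\Lambda,\qquad\E[|s_{k_*}|\mid\mathcal F_1]\leq C\Lambda. \]
By Montel's theorem and the maximum principle, there is $\eta_0>0$ such that a holomorphic function $g$ on $B$
with $\sup_B|g|=1$ and $\sup_{B'}|g|\geq e^{-\eta_0}$ satisfies $|g|\geq1/2$ on $B'$. On $J_{k_*}$, the periodic
orbit equals $Z_{k_*}(\zeta)$ for some $\zeta\in B'$. Hence
\begin{equation}\label{eq:point}
\log|H(z_j)|\geq s_{k_*}-\log2,
\end{equation}
except on an event of probability at most $C/\Lambda$.

The distribution of the words is invariant under cyclic shifts. So the same holds at each of the at most
$3Lm=O(\log\Lambda)$ positions in a period, with its own variable $s_{k_*}$. For large $\Lambda$, the inequality
\eqref{eq:point} holds at all positions with probability at least $3/4$. By Markov's inequality, the sum of the
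variables $|s_{k_*}|$ is at most $Cm\Lambda$ with probability at least $1/2$. When both events occur, the average
of $\log|H|$ over $(z_j)$ is at least $-C\Lambda$, as required.
\end{proof}

\section{Resonances for almost every perturbation}\label{sec:proof}

In this section $k$ is a large integer and $\Lambda=k^{1/d}$. Any factor $e^{O(k\log k)}$ is then negligible
compared with $e^{k\Lambda}$. We write $\partial_i$ for the derivative with respect to the first coordinate of
$\xi_i$.

\subsection{Interpolation on periodic orbits}

\begin{prop}\label{prop:derivative}
Suppose that $T_{X_{\xi^0}}$ is non-degenerate. There are $C_1,k_0,\eps_4>0$ such that, whenever $k\geq k_0$ and
$\xi\in\Xi$ satisfies $\|X_\xi-X_{\xi^0}\|_U<\eps_4$, there are $n\in[k,2k]$ and indices $i_1,\dots,i_n$ with
\[
\mu_{i_1},\dots,\mu_{i_n}\leq C_1k\Lambda,\qquad
\big|\partial_{i_1}\cdots\partial_{i_n}a_n(X_\xi)\big|\geq e^{-C_1k\Lambda}.
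\]
\end{prop}

\begin{proof}
Put $X=X_\xi$ and $G=T_X$, with $\eps_4$ so small that Proposition~\ref{prop:orbits} applies to $G$. All
constants below are independent of $\xi$ and $k$.

\emph{Step 1: an invariant set.} We build a finite invariant set $S$ by adding periodic orbits one at a time,
starting from the empty set. Suppose that $\#S<k$. Consider the real polynomials in the $d$ coordinates forming a
chart on $M_0$, of degree at most $\lceil\Lambda\rceil$ in each. They form a space of dimension greater than $k$,
so some non-zero element $P$ vanishes on $S$. Normalise its largest coefficient to have modulus $1$. Then
$|P|\leq e^{C\Lambda}$ on any fixed bounded subset of $\C^{d'}$. As the chart covers a cube, we also have
$\sup_{M_0}|P|\geq e^{-C\Lambda}$.

Apply Proposition~\ref{prop:orbits} to $H=e^{-C\Lambda}Pwv_X$, with $\Lambda$ replaced by a fixed multiple. We
obtain a periodic orbit $O$ with $\#O\leq C\log\Lambda$ and
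\begin{equation}\label{eq:product}
\prod_{x\in O}|P(x)w(x)v_X(x)|\geq e^{-C\Lambda\#O}.
\end{equation}
In particular $O$ is disjoint from $S$. For $s\in O$ define the polynomial
\[ q_s(z)=P(z)\prod_{s'\in O\setminus\{s\}}\ \sum_{l=1}^{d'}(z_l-s'_l)^2. \]
It vanishes on $S\cup O\setminus\{s\}$, and is bounded by $e^{C\Lambda}$ on fixed bounded sets. Since $G$ is
expansive and Lipschitz, with constants uniform in $\xi$, distinct points of $O$ are at least $e^{-C\#O}$ apart.
Hence
\[ |q_s(s)|\geq e^{-C(\#O)^2}|P(s)|\geq e^{-C\Lambda}|P(s)|. \]
We add $O$ to $S$, and stop as soon as $n=\#S\geq k$. Then $n\leq2k$.

\emph{Step 2: the test function.} List $S$ as $s_1,\dots,s_n$ in the order of construction, and put
$q_j=q_{s_j}$ and $x_j=G^{-1}s_j$. Since $S$ is invariant, $x=(x_1,\dots,x_n)$ belongs to some
$\mathcal P_\sigma$. In Section~\ref{sec:formula} we take
\[ f_j=q_j^2,\qquad f_{n+j}=z_1q_j^2\qquad(1\leq j\leq n). \]
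Both functions vanish to second order at $s_i$ for $i<j$. After rows and columns are grouped in pairs, the matrix
defining $E(x)$ is block triangular, and its $j$-th diagonal block has determinant $q_j(s_j)^4v_X(x_j)$. The
factors in \eqref{eq:product} are each bounded above by $e^{C\Lambda}$, so the products of $|P|$, $|w|$ and
$|v_X|$ over $O$ are separately at least $e^{-C\Lambda\#O}$. Therefore
\[ |E(x)|\prod_j|w(x_j)|\geq e^{-Ck\Lambda}. \]
As $\mathcal J_\sigma(x)\leq C^n$, Proposition~\ref{prop:formula} gives $|D^na_n(X)[W]|\geq e^{-Ck\Lambda}$.

In each of the $(2n)!^2$ terms of $W$, every factor $h_j$ has the form
$f_\alpha\,(f_{\alpha'}\circ G)\,(f_{\alpha''}\circ G)\,\dot f_{\alpha'''}\,w$, so $\|h_j\|_U\leq e^{C\Lambda}$.
Selecting the largest term and normalising, we find $h_1,\dots,h_n$ in the unit ball of $\Hol(U)$ with
\begin{equation}\label{eq:multi}
|D^na_n(X)[h_1e,\dots,h_ne]|\geq e^{-C'k\Lambda}.
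\end{equation}

\emph{Step 3: expansion in eigenfunctions.} By Lemma~\ref{lem:holo} and Cauchy's estimates, $D^na_n(X)$ has norm
at most $(Cn)^n$ as a multilinear form on $\Hol(U_0)^{d'}$. Expand each $h_j$ in the basis $(\psi_i)$. By
\eqref{eq:eigen}, the terms with $\sum_j\mu_{i_j}>C''k\Lambda$ contribute at most
\[ (Cn)^n\,e^{-c_0C''k\Lambda}\Big(\sum_ie^{-c_0\mu_i}\Big)^n \]
to \eqref{eq:multi}. For large $C''$ this is less than half the right-hand side. The moduli of the coefficients of
the remaining terms sum to at most $C^n$. So for some indices with $\sum_j\mu_{i_j}\leq C''k\Lambda$ we have
$|D^na_n(X)[\psi_{i_1}e,\dots,\psi_{i_n}e]|\geq e^{-Ck\Lambda}$. By \eqref{eq:random}, the required partial
derivative is this quantity multiplied by $\eps^n\exp(-\beta\sum_j\mu_{i_j})\geq e^{-Ck\Lambda}$.
\end{proof}

\subsection{From derivatives to resonances}

We shall use the Remez inequality of Brudnyi and Ganzburg \cite{BG}. If $Q$ is a real polynomial of degree at most
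$D$ on a cube $\mathcal Q\subset\R^m$, and $\mathcal E\subset\mathcal Q$ has positive measure, then
\begin{equation}\label{eq:remez}
\sup_{\mathcal Q}|Q|\leq\big(4m|\mathcal Q|/|\mathcal E|\big)^D\sup_{\mathcal E}|Q|.
\end{equation}

\begin{prop}\label{prop:coeff}
For almost every $\xi\in\Xi$ there is $C_2>0$ such that
\begin{equation}\label{eq:coeff}
\max_{k\leq n\leq2k}|a_n(X_\xi)|\geq\exp\big(-C_2k^{1+1/d}\big)\qquad\text{for all large }k.
\end{equation}
\end{prop}

\begin{proof}
Let $\xi^0,C_1,\eps_4$ be as in Proposition~\ref{prop:derivative}, and let
$\mathcal V=\{\xi\in\Xi\colon\|X_\xi-X_{\xi^0}\|_U<\eps_4/2\}$. By Proposition~\ref{prop:generic}, countably many
such open sets cover almost all of $\Xi$. By the Borel--Cantelli lemma, it suffices to show that, for large $k$,
the inequality in \eqref{eq:coeff} with $C_2=C_1+4$ fails on a subset of $\mathcal V$ of measure at most $k^{-2}$.

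Call \emph{active} the first coordinates of those $\xi_i$ with $\mu_i\leq C_1k\Lambda$. Their number $m$ is
$O(k^{d+1})$. Freeze all other coordinates, and divide $[-1,1]^m$ into equal cubes of half-side
$\varrho=1/\lceil e^\Lambda\rceil$. By Fubini's theorem, it is enough to show that the inequality fails on a
proportion at most $k^{-2}$ of each cube meeting $\mathcal V$.

For large $k$, Proposition~\ref{prop:derivative} applies at the centre $\xi^*$ of such a cube, and provides some
$n\in[k,2k]$. Let
\[ g(y)=a_n(X_{\xi^*+\varrho y}),\qquad y\in[-1,1]^m, \]
and let $Q$ be the Taylor polynomial of $g$ at $0$ of degree $D=\lceil(C_1+5)k\rceil$. By Lemma~\ref{lem:holo},
the function $z\mapsto a_n(X_{\xi^*+zy})$ is holomorphic and bounded by $C^n$ for $|z|\leq1$. Hence
\begin{equation}\label{eq:taylor}
|g-Q|\leq C^n\varrho^D\leq C^{2k}e^{-(C_1+5)k\Lambda}\qquad\text{on }[-1,1]^m.
\end{equation}
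Some partial derivative of $Q$ of order $n$ at $0$ has modulus at least $\varrho^ne^{-C_1k\Lambda}$. By Markov's
inequality for polynomials, each differentiation increases the supremum on $[-1,1]^m$ by a factor at most $D^2$.
Thus $\sup|Q|\geq D^{-2n}\varrho^ne^{-C_1k\Lambda}$. By \eqref{eq:remez}, outside a proportion at most $k^{-2}$ of
the cube,
\[ |Q|\geq(4mk^2)^{-D}D^{-2n}\varrho^ne^{-C_1k\Lambda}\geq e^{-(C_1+3)k\Lambda}. \]
In the last step we used $\varrho^n\geq2^{-2k}e^{-2k\Lambda}$, and that the remaining factors are
$e^{-O(k\log k)}$. With \eqref{eq:taylor}, this gives $|g|\geq e^{-(C_1+4)k\Lambda}$ at the same points.
\end{proof}

It remains to pass from the coefficients of the determinant to its zeros.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\xi$ satisfy \eqref{eq:coeff}, and put $G=T_{X_\xi}$, $N=N_{G,w}$ and
$\mathcal M(R)=\max_{|z|=R}|d_{G,w}(z)|$. For large $R$, take $k=\lfloor(\log R/2C_2)^d\rfloor$. Cauchy's estimates
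and \eqref{eq:coeff} give
\[ \log\mathcal M(R)\geq k\log R-C_2k^{1+1/d}\geq\tfrac12k\log R\geq c\log^{d+1}R. \]
By \eqref{eq:upper}, the entire function $d_{G,w}$ has order zero, so $d_{G,w}(z)=\prod_n(1-\lambda_nz)$ by
Hadamard's theorem. Splitting the product according to whether $|\lambda_n|\geq1/R$, and using \eqref{eq:upper}
again, we get
\begin{align*}
\log\mathcal M(R)&\leq N(1/R)\log(1+|\lambda_1|R)+\sum_{l\geq0}e^{-l}N(e^{-l-1}/R)\\
&\leq2N(1/R)\log R+O(\log^dR).
\end{align*}
Comparing the two bounds yields $N(1/R)\geq c\log^dR$ for all large $R$. This is the lower bound in
\eqref{eq:main}, and the upper bound is \eqref{eq:upper}. The estimates for $|\lambda_n|$ follow, because
$|\lambda_n|\geq r$ if and only if $N(r)\geq n$.
\end{proof}

\appendix
\section{Auxiliary results}

\begin{proof}[Proof of Lemma~\ref{lem:shadow}]
Let $G_j=\phi_{x_{j+1}}^{-1}\circ G\circ\phi_{x_j}$. The splitting and the adapted norm are continuous. So there is
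$\theta_0<1$ such that, for any $\eta>0$, if $\rho$ and then $\eps_1$ are small enough, we can write
\[ G_j(v)=(L_j^uv^u,L_j^sv^s)+R_j(v)\qquad(|v|\leq\rho), \]
where $\|(L_j^u)^{-1}\|,\|L_j^s\|\leq\theta_0$, the map $R_j$ is $\eta$-Lipschitz, and $|R_j(0)|\leq C\eps_1$. Fix
$\eta$ with $\theta=\theta_0+\eta<1$, and take $\eps_1$ with $C\eps_1\leq(1-\theta)\rho/4$. Shadowing orbits are
the solutions of
\[
v_{j+1}^s=L_j^sv_j^s+R_j(v_j)^s,\qquad v_j^u=(L_j^u)^{-1}\big(v_{j+1}^u-R_j(v_j)^u\big).
\]
With the data held fixed if $J$ is finite, the right-hand sides define a $\theta$-contraction of the ball of radius
$\rho$ in the supremum norm. It preserves the ball of radius $\max(|\zeta|,\rho/4)$, where we read $\zeta=0$ if
$J=\Z$. It depends holomorphically on all parameters, and preserves real sequences if $G$ and $\zeta$ are real.
This proves (i).

For two solutions, the differences $d_j=|v_j-\tilde v_j|$ satisfy $\sup_jd_j\leq|\zeta-\tilde\zeta|$, and
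\begin{equation}\label{eq:dich}
d_j\leq\theta\max(d_{j-1},d_j,d_{j+1})
\end{equation}
at interior indices. Iterating \eqref{eq:dich} gives (ii).

In (iii), periodicity follows from uniqueness. The norms $d_j$ of a solution of the linearised equation also
satisfy \eqref{eq:dich}. If the solution is non-zero, then $d_j$ grows by a factor at least $1/\theta$ at every step
along some forward or backward half-line. Applied to an eigenvector of $D_{z_0}G^m$, this shows that its eigenvalue
$\omega$ has $|\omega|\geq\theta^{-m}$ or $|\omega|\leq\theta^m$. In both cases $|1-\omega|\geq1-\theta$.
\end{proof}

\begin{lem}\label{lem:null}
Let $\mathcal C\subset\Xi$ be a product of intervals of positive length, all but finitely many equal to $[-1,1]$.
Let $g$ be holomorphic on an open subset of $\Hol(U_0)^{d'}$ containing $X_\xi$ for all $\xi\in\mathcal C$. If
$\xi\mapsto g(X_\xi)$ does not vanish identically on $\mathcal C$, its zero set in $\mathcal C$ has measure zero.
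\end{lem}

\begin{proof}
The function is continuous in the product topology. So there are values of finitely many coordinates for which it
is non-zero, whatever the other coordinates are. For each choice of the other coordinates, it is then a non-zero
analytic function on a finite-dimensional box, and its zero set there is null. Fubini's theorem finishes the proof.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{A} A. Adam, Generic non-trivial resonances for Anosov diffeomorphisms, \emph{Nonlinearity} 30 (2017),
1146--1164.

\bibitem{BT} V. Baladi and M. Tsujii, Dynamical determinants and spectrum for hyperbolic diffeomorphisms,
\emph{Contemp. Math.} 469 (2008), 29--68.

\bibitem{BN} O. F. Bandtlow and F. Naud, Lower bounds for the Ruelle spectrum of analytic expanding circle maps,
\emph{Ergodic Theory Dynam. Systems} 39 (2019), 289--310.

\bibitem{Bo} E. Bombieri, Algebraic values of meromorphic maps, \emph{Invent. Math.} 10 (1970), 267--287.

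\bibitem{BdM} L. Boutet de Monvel, Convergence dans le domaine complexe des s\'eries de fonctions propres,
\emph{C. R. Acad. Sci. Paris} 287 (1978), A855--A856.

\bibitem{BG} Yu. A. Brudnyi and M. I. Ganzburg, On an extremal problem for polynomials in $n$ variables,
\emph{Math. USSR Izv.} 7 (1973), 345--356.

\bibitem{CFL} X. Cabr\'e, E. Fontich and R. de la Llave, The parameterization method for invariant manifolds I, II,
\emph{Indiana Univ. Math. J.} 52 (2003), 283--328 and 329--360.

\bibitem{D} J.-P. Demailly, Regularization of closed positive currents and intersection theory,
\emph{J. Algebraic Geom.} 1 (1992), 361--409.

\bibitem{FR} F. Faure and N. Roy, Ruelle--Pollicott resonances for real analytic hyperbolic maps,
\emph{Nonlinearity} 19 (2006), 1233--1252.

\bibitem{Ho} L. H\"ormander, \emph{Notions of Convexity}, Birkh\"auser, 1994.

\bibitem{J} M. J\'ez\'equel, Distribution of Ruelle resonances for real-analytic Anosov diffeomorphisms,
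\emph{Ann. H. Lebesgue} 7 (2024), 673--726. Theorem numbers refer to arXiv:2212.09881.

\bibitem{J26} M. J\'ez\'equel, Properties of resonant states for generic smooth expanding maps, arXiv:2607.25686.

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems},
Cambridge University Press, 1995.

\bibitem{Le} G. Lebeau, A proof of a result of L. Boutet de Monvel, in \emph{Algebraic and Analytic Microlocal
Analysis}, Springer, 2018.

\bibitem{LT} C. Liverani and M. Tsujii, Zeta functions and dynamical systems, \emph{Nonlinearity} 19 (2006),
2467--2473.

\bibitem{M} A. Manning, There are no new Anosov diffeomorphisms on tori, \emph{Amer. J. Math.} 96 (1974), 422--429.

\bibitem{OT} T. Ohsawa and K. Takegoshi, On the extension of $L^2$ holomorphic functions, \emph{Math. Z.} 195 (1987),
197--204.

\bibitem{PS} M. Pollicott and B. Sewell, Explicit examples of resonances for Anosov maps of the torus,
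\emph{Nonlinearity} 36 (2023).

\bibitem{Ru} H. H. Rugh, The correlation spectrum for hyperbolic analytic maps, \emph{Nonlinearity} 5 (1992),
1237--1263.

\bibitem{Sj} J. Sj\"ostrand, Eigenvalue distribution for non-self-adjoint operators on compact manifolds with small
multiplicative random perturbations, \emph{Ann. Fac. Sci. Toulouse Math.} 19 (2010), 277--301.

\bibitem{SBJ17} J. Slipantschuk, O. F. Bandtlow and W. Just, Complete spectral data for analytic Anosov maps of the
torus, \emph{Nonlinearity} 30 (2017), 2667--2686.

\bibitem{SBJ22} J. Slipantschuk, O. F. Bandtlow and W. Just, Resonances for rational Anosov maps on the torus,
arXiv:2211.05925.

\end{thebibliography}

\end{document}
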